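\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ctx}{\mathrm{ctx}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{Economic Calculation Requires Polynomial Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dobzinski, Nisan and Oren showed that approximately efficient allocation needs interaction, but in their settings logarithmically many rounds suffice. We show that two classical settings need polynomially many rounds, even when messages are arbitrary and very long.

For a convex production economy with $m$ goods, one firm and one consumer, we determine the whole tradeoff. The best approximation ratio of an $r$-round protocol with polynomial communication is $1+\sqrt m/r$, up to a factor of $m^{o(1)}$. Thus a constant approximation takes $m^{1/2\pm o(1)}$ rounds, and a simple price adjustment process is essentially optimal.

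For combinatorial auctions that are promised to have a strict Walrasian equilibrium, $\Omega(m/\log m)$ rounds are needed before the promise is of essentially any use. For a constant number of bidders, $O(m\log m)$ rounds give exact efficiency.
\end{abstract}

\section{Introduction}

Hayek \cite{H45} argued that the difficulty of running an economy lies in moving information: technologies and tastes are known only to the people who have them. Hurwicz \cite{Hur73} turned this into a comparison between protocols. A planner collects long reports once, whereas a market exchanges short messages again and again. Dobzinski, Nisan and Oren \cite{DNO14} used communication complexity to show that the repetition matters. In matching markets and in subadditive combinatorial auctions, one round of short messages loses a polynomial factor of the welfare.

How long must the exchange go on? In the settings of \cite{DNO14}, not long. There $r$ rounds give a ratio of roughly $m^{1/(r+1)}$ for $m$ goods, so logarithmically many rounds nearly remove the loss. Later work showed that close to logarithmically many rounds are necessary, for matching \cite{ANRW15,BO17} and for auctions \cite{A17}. It also extended the one-round impossibility to gross substitutes \cite{DRV22}. These results leave room for an answer to Hayek: a planner who may send out a few follow-up questionnaires might do about as well as any market.

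We show that this answer fails in two settings where efficient outcomes are supported by prices and can be found with polynomial communication. Both require a number of rounds that is polynomial in the number of goods. The lower bounds hold for randomized protocols, and they assume nothing about the form of the messages, the agents' computational power, or their incentives.

\subsection{Production Economies}

The calculation debate was about production, and we take the simplest production economy. A firm knows the convex set of bundles that it can produce. A consumer knows her concave and nondecreasing utility. The goal is a producible bundle of nearly maximum utility. Our main result is the following.

\medskip\noindent
{\bf Theorem:} Consider $r$-round protocols for production economies with $m$ goods.
\begin{itemize}
\item Every protocol with messages of polynomial length has approximation ratio at least $m^{1/2-o(1)}/r$. Moreover, for every $\epsilon>0$ there is a $\delta>0$ such that, for large $m$, the ratio is at least $m^{1/2-\epsilon}/r$ even with messages of $2^{m^\delta}$ bits.
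\item For every $r\ge3$ there is a deterministic protocol with messages of length $poly(m,r)$ and approximation ratio $1+O(\sqrt m/r)$.
\end{itemize}

So $r$ rounds improve the ratio by a factor of only about $r$. In particular, $m^{o(1)}$ rounds are essentially no better than three. The protocol that attains the bound is a t\^atonnement, in which prices move by the excess demand. The lower bound says that no richer language makes the market converge substantially faster. It is robust: the hard instances have only $0/1$ coefficients, and it extends to larger economies by adding idle agents.

The upper bound combines two standard tools, John's ellipsoid and Douglas--Rachford splitting \cite{LM79}. Our contribution is the lower bound. The closest earlier results come from convex optimization. For parallel \emph{queries} in dimension $d$, Nemirovski \cite{N94} proved that about $d^{1/3}$ rounds can be necessary, and Bubeck et al.\ \cite{BJLLS19} raised this to about $d^{1/2}$. Such bounds do not restrict an agent who knows the hard function and can describe it. Arjevani and Shamir \cite{AS15} proved round lower bounds for distributed optimization under a structural assumption on the algorithm, and asked for multi-round bounds without one. Assadi, Karpov and Zhang \cite{AKZ19} proved round--communication tradeoffs for solving low-dimensional linear programs exactly. None of these gives a multiplicative lower bound for monotone problems such as ours.

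We reduce from pointer chasing \cite{PS84,NW93}. A direct reduction spends $r^2$ goods on each of $r$ steps, and so stops at $r\approx m^{1/3}$. To reach $m^{1/2}$ we let the goods used at a step depend on a few earlier pointers and also on a few \emph{later} ones. The later pointers cancel all but one of the places where two candidate plans could overlap heavily. The earlier ones feed a tree of Reed--Solomon codes that removes almost all the remaining overlap.

\subsection{Combinatorial Auctions with Market-Clearing Prices}

Our second setting is the combinatorial auction. With polynomial communication, the best ratio is roughly $\sqrt m$ for general valuations \cite{NS06,BN09} and $e/(e-1)$ for XOS valuations \cite{DNS10,F09}. The hard instances behind these bounds say little about markets, since they need not have market-clearing prices. Nisan and Segal \cite{NS06} used linear programming to exploit such prices when they exist. Suppose, then, that there are prices at which each bidder demands a unique bundle and the market clears. We call this a \emph{strict equilibrium}. Under this promise, exact efficiency takes polynomial communication, but we show that it takes nearly one round per item.

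\medskip\noindent
{\bf Theorem:} Consider auctions with a strict equilibrium and protocols with messages of polynomial length.
\begin{itemize}
\item With $o(m/\log m)$ rounds, the approximation ratio is $\Omega(\sqrt{m/\log m})$ for general valuations. For XOS valuations it is at least $e/(e-1)-\epsilon$, already for a constant number of bidders.
\item With $n$ bidders, $O(nm\log(nm))$ rounds suffice to find the optimal allocation.
\end{itemize}

For a constant number of XOS bidders this is a threshold. Below $m/\log m$ rounds the promise is worthless, and at $m\log m$ rounds it yields full efficiency. The upper bound is an application of a theorem of Jiang \cite{J22}.

\paragraph{Open Questions.}
We do not determine the number of rounds needed for exact efficiency with gross substitutes bidders, and our constructions do not produce such valuations. The equilibrium prices in our auction instances have exponentially fine differences, so it is natural to ask what happens for small integer prices. Our upper bound for production is for two agents, and our bounds for auctions match only when there are few bidders. Finally, can the $m^{o(1)}$ factor in the main theorem be made polylogarithmic?

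\section{Preliminaries}

\noindent\textbf{Protocols.} In each of $r$ rounds, all agents simultaneously write $\ell$ bits on a public blackboard. A message depends on the agent's input, the earlier rounds and public random bits. The outcome is determined by the blackboard and the random bits, and must always be feasible. A protocol has \emph{ratio} $\beta$ if on every instance its expected welfare is at least $\OPT/\beta$. Logarithms are in base $2$.

\medskip\noindent\textbf{Production Economies.} The firm holds a compact convex set $K\subseteq\R^m_+$ with free disposal: if $0\le x'\le x$ and $x\in K$, then $x'\in K$. Each good is measured in units of its maximum output, so $K\subseteq[0,1]^m$ and $K$ contains the unit vectors. The consumer holds a continuous, concave, nondecreasing function $u:\R^m_+\to\R_+$ with $u(0)=0$. An outcome is a point $x\in K$, and its welfare is $u(x)$. We write $x(S)=\sum_{j\in S}x_j$.

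\medskip\noindent\textbf{Combinatorial Auctions.} Bidder $i$ holds a nondecreasing valuation $v_i$ on subsets of $m$ items, with $v_i(\emptyset)=0$. The welfare of an allocation $(A_i)$ is $\sum_i v_i(A_i)$. A valuation is \emph{XOS} if it is a maximum of nonnegative additive functions. A \emph{strict equilibrium} is a partition $(S_i)$ of the items, together with positive item prices $\pi$, such that $S_i$ is the unique maximizer of $v_i(S)-\pi(S)$ for every $i$.

\medskip\noindent\textbf{Pointer Chasing.} Throughout, $m\ge3$ and
\[L=\lceil 10\log(2m\ell)\rceil,\qquad N=2^L .\]
A \emph{pointer} is an $L$-bit string, and a \emph{table} is a function from pointers to some finite set. The tables $g_1,\dots,g_T$ take pointers as values. One agent, Alice, holds those with odd index. Another, Bob, holds those with even index.

A \emph{path} is any sequence $p=(p_1,\dots,p_T)$ of pointers, with the convention $p_0=0^L$. It is \emph{consistent with Alice} if $p_t=g_t(p_{t-1})$ for all odd $t$, and \emph{consistent with Bob} if this holds for all even $t$. Exactly one path, the \emph{true path} $p^*$, is consistent with both.

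The next lemma follows the usual argument for pointer chasing \cite{NW93,Y20}. We include the proof because we also apply it to additional tables and agents. For random variables $V$ and $Z$, let $\Delta(V\mid Z)$ be the expected total variation distance between the law of $V$ given $Z$ and the uniform distribution on the range of $V$.

\begin{lemma}\label{lem:pc}
Let $T\le m$, and let there be at most $m$ agents. Suppose that their inputs consist of independent uniformly random tables, among them $g_1,\dots,g_T$. Fix a deterministic protocol, and let $Z_t$ consist of its first $t$ rounds (all of them, if there are fewer) and $p^*_1,\dots,p^*_t$. Then the agents' inputs are independent given $Z_t$. Moreover, if $1\le t\le T$ and $\phi$ is a table whose holder does not hold $g_t$, then
\[\Delta(\phi(p^*_t)\mid Z_t)\le m^{-3}.\]
\end{lemma}

\begin{proof}
We may regard $p^*_t$ as part of the round-$t$ message of the holder of $g_t$. Then $Z_t$ is the transcript of a protocol, and conditioning on a transcript preserves independence of the inputs.

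Let $\eta=2(2m\ell)^{-4}$. We prove the bound $t\eta\le m^{-3}$ by induction on $t$. Note that $\Delta(p^*_t\mid Z_{t-1})\le(t-1)\eta$. For $t=1$ this holds because $p^*_1$ is uniform, and for $t>1$ it is the induction hypothesis with $\phi=g_t$.

Let $U$ consist of $Z_{t-1}$ and the round-$t$ message of the holder of $\phi$. For a pointer $y$, let $d_U(y)\in[0,1]$ be the distance of the law of $\phi(y)$ given $U$ from uniform. Given $Z_{t-1}$, the input of the holder of $\phi$ is independent of $p^*_t$ and of the other round-$t$ messages. Hence $\phi$ has the same law given $Z_t$ as given $U$, and $p^*_t$ has the same law given $U$ as given $Z_{t-1}$. Therefore
\[\Delta(\phi(p^*_t)\mid Z_t)=\E\, d_U(p^*_t)\le (t-1)\eta+\frac1N\sum_y\E\, d_U(y).\]
The entries of $\phi$ are independent and uniform, so
\[\sum_y I(\phi(y);U)\le H(U)\le m^2\ell+mL\le4(2m\ell)^2.\]
By Pinsker's inequality and concavity, $\frac1N\sum_y\E\, d_U(y)\le\sqrt{H(U)/N}\le\eta$.
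\end{proof}

\section{A Lower Bound for Production Economies}

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that for every integer $k\ge1$, every randomized $r$-round protocol for production economies with $\ell$-bit messages has ratio at least
\[\beta_0=\frac{\sqrt m}{r^{1+3/(2k)}\,\bigl(c\log(m\ell)\bigr)^{3k^2}} .\]
\end{theorem}

\begin{corollary}
If $\ell=poly(m)$, the ratio is at least $m^{1/2-o(1)}/r$. For every $\epsilon>0$ there is a $\delta>0$ such that if $\ell\le2^{m^\delta}$ and $m$ is large, the ratio is at least $m^{1/2-\epsilon}/r$.
\end{corollary}

\begin{proof}
We may assume $r\le\sqrt m$. For the first statement take $k=\lceil(\log m)^{1/4}\rceil$. For the second take $k=\lceil2/\epsilon\rceil$ and $\delta=\epsilon/(6k^2)$.
\end{proof}

The firm will play Alice and the consumer will play Bob. To every path $p$ we assign two sets of goods, a plan $X(p)$ and a requirement $Y(p)$. We want $X(p)\cap Y(p')$ to be large if $p$ and $p'$ are consistent with Bob and end differently. We want it to be small if both are consistent with Alice. In the first case the paths can part only at odd steps, and in the second case only at even steps.

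The obvious construction tests, at each odd step $t$, whether $p_{t-1}=p'_{t-1}$ and $p_t\ne p'_t$. An exact equality test needs $N$ goods, which is far too many. Approximate tests make errors that add up over the $T$ steps, and the natural test with error $1/T$ takes about $T^2$ goods. We get by with about $T$ goods per step.

Subsection~\ref{sub:crit} singles out one place where two paths part. Subsection~\ref{sub:goods} builds the sets, and Subsection~\ref{sub:red} gives the reduction. We use an odd integer $B\ge3$ and an integer $s\ge1$, both chosen at the end, and we set
\[D=k^2,\qquad W=B^k,\qquad T=B^D=W^k,\qquad \lambda=DBL .\]

\subsection{The Critical Step}\label{sub:crit}

Consider the complete $B$-ary tree of depth $D$, with leaves $1,\dots,T$ from left to right. For a node $v$ whose rightmost leaf is $t$, write $p[v]=p_t$. We count a node among its own ancestors. A \emph{left sibling} of $v$ is any node to its left with the same parent.

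The \emph{context} $\ctx_v(p)$ is the list of pointers $p[w]$, where $w$ ranges over the left siblings of the ancestors of $v$. Its length depends only on $v$ and is at most $\lambda$ bits. The context of a node contains the contexts of its ancestors.

\begin{definition}
Fix two paths $p,p'$. A node $v$ is \emph{matched} if $\ctx_v(p)=\ctx_v(p')$. It is \emph{split} if $p[w]\ne p'[w]$ for every ancestor $w$ of $v$ other than the root. It is \emph{critical} if it is both matched and split.
\end{definition}

Each of the three properties passes from a node to its ancestors, and the root has all three. The critical nodes are the ones visited by a $B$-ary search for a disagreement, as in refereed games \cite{FK97}.

\begin{lemma}\label{lem:crit}
For any two paths $p,p'$:
\begin{enumerate}
\item There is at most one critical node at each depth.
\item If $p_T\ne p'_T$, then some leaf is critical.
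\item If the leaf $t$ is critical, then $p_{t-1}=p'_{t-1}$ and $p_t\ne p'_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $v$ and $v'$ are critical and have the same depth, with $v$ to the left of $v'$. Let $w$ and $w'$ be their ancestors among the children of their lowest common ancestor. Since $v$ is split, $p[w]\ne p'[w]$. But $w$ is a left sibling of $w'$ and $v'$ is matched, so $p[w]=p'[w]$, a contradiction.

(2) Let $v$ be a critical internal node with $p[v]\ne p'[v]$. The root is one. The last child of $v$ carries the same pointers as $v$, so there is a first child $w$ with $p[w]\ne p'[w]$. The context of $w$ consists of the context of $v$ and the pointers of the earlier children. Hence $w$ is critical, and we can continue down to a leaf.

(3) We have $p_t\ne p'_t$ because $t$ is split. If $t=1$, then $p_0=p'_0$ by convention. Otherwise, let $w$ be the deepest ancestor of $t$ that has a left sibling. Then $t$ is the leftmost leaf of $w$, and $t-1$ is the rightmost leaf of the sibling just before $w$. So $p_{t-1}$ is part of $\ctx_t(p)$.
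\end{proof}

\subsection{The Goods}\label{sub:goods}

We now view the same tree at a coarser scale. For $0\le d\le k$, \emph{level $d$} consists of the nodes at depth $dk$. Level $k$ thus consists of the leaves. A node at level $d<k$ has $W$ descendants at level $d+1$. We call them its \emph{successors} and number them $1,\dots,W$. We also give each odd leaf $s$ successors, numbered $1,\dots,s$, which we call \emph{tokens}. A token $\tau$ determines a chain $v_0,v_1,\dots,v_k,\tau$ of successors, starting at the root.

Choose primes $Q\in[W,2W]$ and $Q'\in[s,2s]$. For a path $p$ and a node $v$ at level $d\ge1$, let $F_{v,p}$ be the polynomial whose coefficients are the bits of $\ctx_v(p)$. It is taken over $\mathbb F_Q$ if $d<k$, and over $\mathbb F_{Q'}$ if $d=k$. The path $p$ gives the $i$th successor of $v$ the \emph{label} $F_{v,p}(i)$.

If $v$ is matched, then $p$ and $p'$ give all its successors the same labels. If not, then $F_{v,p}-F_{v,p'}$ is a nonzero polynomial of degree less than $\lambda$, and the evaluation points are distinct. Hence:
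\begin{equation}\label{eq:rs}
\text{an unmatched node has at most $\lambda$ successors with the same label in $p$ and $p'$.}
\end{equation}
The \emph{address} of a token $\tau$ under $p$ is the list of labels of $v_2,\dots,v_k,\tau$. It lies in $\mathbb F_Q^{k-1}\times\mathbb F_{Q'}$.

\paragraph{The Sets.}
There is a good for each tuple
\[\bigl(\tau,\ \alpha,\ (i_1,b_1),\dots,(i_D,b_D)\bigr),\]
where $\tau$ is a token, $\alpha\in\mathbb F_Q^{k-1}\times\mathbb F_{Q'}$, $i_h\in[L]$ and $b_h\in\{0,1\}$. The number of goods is at most
\begin{equation}\label{eq:count}
Ts\cdot(2W)^{k-1}\cdot2s\cdot(2L)^D=2^k(2L)^D\,T^2s^2/W .
\end{equation}
Let $w_h(\tau)$ be the ancestor at depth $h$ of the leaf of $\tau$. The good above belongs to
\begin{itemize}
\item $X(p)$, if $\alpha$ is the address of $\tau$ under $p$, and for every $h$, bit $i_h$ of $p[w_h(\tau)]$ equals $b_h$;
\item $Y(p)$, if $\alpha$ is the address of $\tau$ under $p$, and for every $h$, bit $i_h$ of $p[w_h(\tau)]$ differs from $b_h$.
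\end{itemize}

\begin{lemma}\label{lem:overlap}
Let $a=kW\lambda^kL^D$. If the pair $p,p'$ has an odd critical leaf, then $|X(p)\cap Y(p')|\ge s$. Otherwise $|X(p)\cap Y(p')|\le a$.
\end{lemma}

\begin{proof}
Let $\dist$ denote Hamming distance. A token $\tau$ contributes nothing to the intersection if its addresses under $p$ and $p'$ differ. If they agree, it contributes exactly
\[\prod_{h=1}^D\dist\bigl(p[w_h(\tau)],\,p'[w_h(\tau)]\bigr)\]
goods. This product is $0$ if the leaf of $\tau$ is not split, and lies between $1$ and $L^D$ if it is split.

Suppose that an odd leaf is critical. All its ancestors are matched, so each of its $s$ tokens has the same address under both paths. Each of them contributes at least one good.

Now suppose that no odd leaf is critical. Let $\tau$ be a token with a nonzero contribution, and let $v_0,\dots,v_k$ be its chain. The leaf $v_k$ is odd and split, so it is not matched. Let $d\ge1$ be the first index for which $v_d$ is not matched. We count the possible tokens for a fixed $d$.

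The node $v_{d-1}$ is matched, and it is split because $v_k$ is. By Lemma~\ref{lem:crit} there is at most one such node, and so there are at most $W$ choices for $v_d$. The nodes $v_d,\dots,v_k$ are all unmatched, and the two addresses of $\tau$ agree. By \eqref{eq:rs}, there are at most $\lambda$ choices for each of $v_{d+1},\dots,v_k,\tau$ in turn.

This gives at most $W\lambda^k$ tokens for each of the $k$ values of $d$. Each contributes at most $L^D$ goods.
\end{proof}

\subsection{The Reduction (Pointer Chasing $\rightarrow$ Production)}\label{sub:red}

The \emph{answer} of a path $p$ is the first bit of $p_T$. Suppose that \eqref{eq:count} is at most $m$, and pad with unused goods. Given their tables, the two agents define an economy without communicating.
\begin{itemize}
\item The firm takes the unit vectors, and the indicator vectors of $X(p)$ for all paths $p$ that are consistent with Alice and have answer $1$. The set $K$ is their convex hull, closed under free disposal.
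\item The consumer's utility is $u(z)=\min_p z(Y(p))$, over all paths $p$ that are consistent with Bob and have answer $0$. Such paths exist, because $T$ is odd and so Bob's tables leave $p_T$ free.
\end{itemize}

\begin{lemma}\label{lem:gap}
If the true path has answer $1$, then $\OPT\ge s$. If it has answer $0$, then $\OPT\le a$.
\end{lemma}

\begin{proof}
Suppose $p^*$ has answer $1$, so that the firm can produce $X(p^*)$. Let $p$ be consistent with Bob and have answer $0$. By Lemma~\ref{lem:crit}, the pair $p^*,p$ has a critical leaf $t$, with $p^*_{t-1}=p_{t-1}$ and $p^*_t\ne p_t$. Both paths are consistent with Bob, so $t$ is odd. Lemma~\ref{lem:overlap} gives $|X(p^*)\cap Y(p)|\ge s$. This holds for every such $p$, so $\OPT\ge s$.

Suppose $p^*$ has answer $0$, so that $u(z)\le z(Y(p^*))$ for all $z$. If $p$ is consistent with Alice, then by the same reasoning any critical leaf of the pair $p,p^*$ is even. Hence $|X(p)\cap Y(p^*)|\le a$. A unit vector has $z(Y(p^*))\le1\le a$. By linearity, $z(Y(p^*))\le a$ on all of $K$.
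\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\beta_0>1$. Let $B$ be the least odd integer that is at least $(r+2)^{1/D}$. Then $r+2\le T\le3^{D+1}r$. Let
\[\sigma=\frac1T\sqrt{\frac{mW}{2^k(2L)^D}} .\]
Since $\lambda^k=W(DL)^k$ and $W=T^{1/k}$, we have
\[\frac\sigma a=\frac{\sqrt m}{T^{1+3/(2k)}\cdot k\,D^k\,2^{(k+D)/2}\,L^{3D/2+k}}\ \ge\ 4\beta_0\]
if $c$ is a large enough absolute constant. Here we used $k\le D$, $D^k\le4^D$ and $L=O(\log(m\ell))$. In particular $\sigma\ge1$. Take $s=\lfloor\sigma\rfloor$. Then $s\ge2a\beta_0$, the quantity \eqref{eq:count} is at most $m$, and consequently $T\le m$.

Suppose that some protocol has ratio $\beta\le\beta_0$. Run it on the economy above, and let $x$ be its output. Add one round in which the consumer announces whether the event $\mathcal E=\{u(x)>a\}$ occurred. If the answer of $p^*$ is $0$, then $\mathcal E$ never occurs. If the answer is $1$, then
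\[\OPT/\beta\le\E\,u(x)\le a+\Pr[\mathcal E]\cdot\OPT\qquad\text{and}\qquad\OPT\ge s\ge2a\beta,\]
so $\Pr[\mathcal E]\ge1/(2\beta)\ge1/(2m)$.

Now choose the tables uniformly at random, so that the answer is a uniform bit. We can fix the protocol's random bits so that
\[\Pr[\mathcal E\text{ and the answer is }1]-\Pr[\mathcal E\text{ and the answer is }0]\ge\frac1{4m}.\]
The protocol has $r+1\le T-1$ rounds, so $\mathcal E$ is determined by $Z_{T-1}$. By Lemma~\ref{lem:pc} with $t=T-1$ and $\phi=g_T$, the left-hand side is at most $2m^{-3}<1/(4m)$. This is a contradiction.
\end{proof}

\section{An Algorithm for Production Economies}

\begin{theorem}
For every integer $J\ge1$ there is a deterministic protocol for production economies with $2J+1$ rounds, messages of $O(mJ\log^2(mJ))$ bits, and ratio at most $(1+1/J)(1+6\sqrt m/J)$.
\end{theorem}

The first round fixes the units of the goods. The symmetric convex body $\tilde K=\{x:(|x_1|,\dots,|x_m|)\in K\}$ has a unique inscribed ellipsoid $E$ of maximum volume, and $\tilde K\subseteq\sqrt m\,E$ by John's theorem. Uniqueness makes $E$ invariant under sign changes, so it is axis-parallel. Its semi-axes $d_j$ lie in $[1/\sqrt m,1]$.

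The firm announces each $\sqrt m\,d_j$, rounded up to a power of two, as the new unit of good $j$. Let $\mathbb B_+$ be the nonnegative part of the Euclidean unit ball, and let $\rho=1/(2\sqrt m)$. In the new units,
\[\rho\,\mathbb B_+\subseteq K\subseteq\mathbb B_+ .\]
The consumer computes $\gamma_0=\max\{u(z):z\in\rho\,\mathbb B_+\}$. By concavity, $\gamma_0\le\OPT\le\gamma_0/\rho$.

Let $P_C$ denote Euclidean projection onto $C$. Vectors are rounded to a fixed grid that makes the rounding error at most $\eta=1/(4J)$ in norm.

\subsubsection*{The Algorithm}

For each $i=0,\dots,\lceil J\log(1/\rho)\rceil$, run the following thread in parallel. Its target is $\gamma=\gamma_0(1+1/J)^i$, and its set of acceptable bundles is $G=\{z\ge0:u(z)\ge\gamma\}$.
\begin{enumerate}
\item Set the prices to $\pi_0=0$.
\item For $t=0,\dots,J-1$:
\begin{enumerate}
\item The firm announces its supply $x_t$, which is $P_K(\pi_t)$ rounded down.
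\item The consumer computes her demand $z_t$, which is $P_G(2x_t-\pi_t)$ rounded up, and the new prices $\pi_{t+1}=\pi_t+z_t-x_t$. If $G$ is empty or $\|\pi_{t+1}\|>3$, she aborts the thread. Otherwise she announces $z_t$.
\end{enumerate}
\end{enumerate}
Take the surviving thread with the largest $i$, and let $\bar z$ be the average of its $z_t$. Output $\bar z/\theta$, where $\theta=1+3/(J\rho)$.

\medskip
The point $P_K(\pi)$ maximizes $\pi\cdot x-\|x\|^2/2$ over $K$. So the firm's response is damped profit maximization, and the prices move by the excess demand.

\begin{proof}
We first show that a thread with $\gamma\le\OPT$ survives. Let $z^*\in K\cap G$. The map
\[\Phi(\pi)=\pi+P_G(2P_K\pi-\pi)-P_K\pi\]
is the average of the identity and the composition of the reflections $2P_K-I$ and $2P_G-I$. Hence it is nonexpansive, and it fixes $z^*$. Projections are nonexpansive too, so rounding gives $\|\pi_{t+1}-\Phi(\pi_t)\|\le4\eta$. Therefore $\|\pi_t-z^*\|\le\|z^*\|+4t\eta\le2$ for all $t\le J$, and so $\|\pi_t\|\le3$.

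Thus the selected thread exists and has $\gamma\ge\OPT/(1+1/J)$. The directions of rounding ensure that $x_t\in K$ and $z_t\in G$. Hence their averages satisfy $\bar x\in K$ and $\bar z\in G$. Summing the price updates gives $\bar z=\bar x+\pi_J/J$. The positive part of $\pi_J/J$ has norm at most $3/J$, so it lies in $\frac{3}{J\rho}K$. It follows that $\bar z\in\theta K$. The output is therefore feasible, and by concavity its utility is at least $\gamma/\theta$.

There are $O(J\log m)$ threads, and each announced vector takes $O(m\log(mJ))$ bits.
\end{proof}

\section{A Lower Bound for Auctions with a Strict Equilibrium}

Recall that $L=\Theta(\log(m\ell))$. The next theorem concerns protocols whose guarantee is required only on instances with a strict equilibrium.

\begin{theorem}\label{thm:auction}\
\begin{enumerate}
\item There is a constant $c>0$ such that every randomized protocol with $1\le r\le cm/L$ rounds has ratio $\Omega(\sqrt{m/L})$, even for valuations with values in $\{0,1\}$.
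\item For every $\epsilon>0$ there are constants $n$ and $c>0$ such that no randomized protocol with $1\le r\le cm/L$ rounds guarantees a $1-1/e+\epsilon$ fraction of the optimal welfare for $n+1$ XOS bidders.
\end{enumerate}
\end{theorem}

We start from the random partitions used in \cite{NS06,DNS10}, where high welfare requires the bidders to find a common index. We add a chain of items that leads to this index. The chain guarantees that market-clearing prices exist, but it cannot be followed in $r$ rounds.

\subsection{The Instances}

The bidders are $0,1,\dots,n$. Bidder $1$ is Alice and bidder $0$ is Bob. Let $T\in\{r,r+1\}$ be even, let $M=\lfloor(m-2LT)/n\rfloor$, and let $N'=N^4$.

There are $2LT$ \emph{chain items} $(t,h,b)\in[T]\times[L]\times\{0,1\}$. For a path $p$, let $C(p)$ be the set of those for which bit $h$ of $p_t$ equals $b$, and let $\bar C(p)$ be the set of the others. There are also $nM$ \emph{main items}, indexed by $[M]\times\mathbb Z_n$. Fewer than $n$ items are left over.

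For each index $j\in[N']$, choose a uniformly random function $f_j:[M]\to\mathbb Z_n$ and put
\[P_{j,i}=\{(x,f_j(x)+i):x\in[M]\}.\]
The sets $P_{j,1},\dots,P_{j,n}$ partition the main items. We use the following properties, where $\epsilon'>0$ is a parameter.
\begin{itemize}
\item[(P1)] If $j\ne j'$, then $P_{j,i}$ meets $P_{j',i'}$ for all $i,i'$.
\item[(P2)] If $j_1,\dots,j_n$ are distinct, then $|\bigcup_iP_{j_i,i}|\le(1-(1-1/n)^n+\epsilon')\,nM$.
\item[(P3)] For every $i$, each main item lies in $P_{j,i}$ for at most $2N'/n$ indices $j$.
\end{itemize}
By the union bound and the Hoeffding and Chernoff bounds, these fail with probability at most $(nN')^2e^{-M/n}$, $(N')^ne^{-2\epsilon'^2M}$ and $me^{-N'/(3n)}$, respectively. So if $M\ge10nL$, we can fix the $f_j$ so that (P1) and (P3) hold. If also $M\ge2nL/\epsilon'^2$, we can have (P2) as well.

In addition to the tables $g_t$, each bidder $i\ge1$ holds a table $\phi_i$ with values in $[N']$. The tables give every bidder a family of \emph{target bundles}.
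\begin{itemize}
\item Bob's targets are $\bar C(p)$ together with the leftover items, for $p$ consistent with Bob.
\item Alice's targets are $C(p)\cup P_{\phi_1(p_T),1}$, for $p$ consistent with Alice.
\item The targets of bidder $i\ge2$ are $P_{\phi_i(y),i}$, for all pointers $y$.
\end{itemize}
In part 1 of the theorem, a bidder values $S$ at $1$ if it contains one of the bidder's targets, and at $0$ otherwise. In part 2 the value is the largest size of an intersection of $S$ with one of these targets, which is an XOS valuation.

We call the input \emph{planted} if $\phi_1(p^*_T),\dots,\phi_n(p^*_T)$ have a common value, which we denote by $j^*$.

\begin{lemma}\label{lem:eq}
Every planted input has a strict equilibrium. Its optimal welfare is $n+1$ in part 1 and $m$ in part 2.
\end{lemma}

\begin{proof}
Give Bob and Alice the targets defined by $p^*$, and give $P_{j^*,i}$ to each bidder $i\ge2$. This partitions the items and has the stated welfare, which is the largest possible.

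We define a weight function $\omega$ on the items. Let $\omega_t=(3m)^{T+1-t}$. A chain item $(t,h,b)$ outside $C(p^*)$ has weight $(-1)^t\omega_t$. The items of $P_{j^*,1}$ have weight $1$, and all other items have weight $0$. We claim that each bidder's assigned target is strictly lighter than all of that bidder's other targets. For $i\ge2$ this follows from (P1). For the other two bidders, note that
\[\omega(C(p))-\omega(C(p^*))=\sum_t(-1)^t\omega_t\,\dist(p_t,p^*_t)=\omega(\bar C(p^*))-\omega(\bar C(p)),\]
and that $\omega_t>m+L\sum_{t'>t}\omega_{t'}$.

If $p\ne p^*$ is consistent with Alice, it first differs from $p^*$ at an even step. The sum then exceeds $m$, which is more than she can save on main items. If $p\ne p^*$ is consistent with Bob, it first differs at an odd step, and the sum is negative. This proves the claim.

Set the prices to $\pi=\frac1{2m}+\xi\omega$, with $\xi>0$ so small that all prices lie in $(0,1/m)$. Under either type of valuation, every demanded bundle is then exactly a target. All targets of a given bidder have the same size and the same value. So the unique demanded bundle is the lightest target.
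\end{proof}

\subsection{The Planted Index Stays Hidden}

Let $\mu_0$ be the distribution in which all tables are independent and uniform. Let $\mu_1$ be $\mu_0$ conditioned on the input being planted. Fix a deterministic $r$-round protocol. We may assume that it is defined on all inputs, planted or not. Its output is determined by $Z_T$, since $T\ge r$.

\begin{lemma}\label{lem:hidden}
Under $\mu_1$, the pair $(Z_T,j^*)$ is within total variation distance $m^{-2}$ of a pair $(Z,j)$ in which $j$ is uniform and independent of $Z$.
\end{lemma}

\begin{proof}
Let $\rho_i(z,j)=N'\cdot\mu_0(\phi_i(p^*_T)=j\mid Z_T=z)$. Under $\mu_0$ an input is planted with probability $(N')^{1-n}$, and the bidders' inputs are independent given $Z_T$. Hence
\[\mu_1(Z_T=z,\ j^*=j)=\mu_0(Z_T=z)\cdot\frac1{N'}\prod_{i=1}^n\rho_i(z,j).\]
Draw $Z$ as $Z_T$ under $\mu_0$, and draw $j$ uniformly and independently. The distance in question is
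\[\E\Bigl(1-\prod_i\rho_i(Z,j)\Bigr)_+\le\sum_i\E\bigl(1-\rho_i(Z,j)\bigr)_+=\sum_i\Delta(\phi_i(p^*_T)\mid Z_T).\]
The table $g_T$ belongs to bidder $0$, so Lemma~\ref{lem:pc} bounds each term by $m^{-3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:auction}]
By Lemma~\ref{lem:eq} and averaging over the random bits, it suffices to bound the expected welfare of a deterministic protocol under $\mu_1$. We have $2LT\le4cm$, and also $m/L\ge1/c$ because $r\ge1$. Let $(A_i)$ be the output.

Under $\mu_1$, the index $j^*$ and the entries $\phi_i(y)$ with $y\ne p^*_T$ are independent and uniform. Call the input \emph{clean} if they are all distinct. This fails with probability at most $(nN)^2/N'\le m^{-3}$.

\emph{Part 1.} Take $n=\lfloor\sqrt{m/L}/5\rfloor$. For small $c$ we have $n\ge2$ and $M\ge10nL$. Call an index $j$ \emph{served} if $P_{j,i}\subseteq A_i$ for at least two bidders $i\ge1$. By (P1), an allocation serves at most one index. So by Lemma~\ref{lem:hidden}, $j^*$ is served with probability at most $1/N'+m^{-2}$.

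Suppose that the input is clean and that two bidders $i,i'\ge1$ both get value $1$. By (P1) their targets use the same index, and by cleanness that index is $j^*$. Thus the welfare is at most $2$, except with probability at most $1/N'+m^{-2}+m^{-3}$. The expected welfare is at most $3$, whereas $\OPT=n+1$.

\emph{Part 2.} Take $n$ large, then $\epsilon'$ small, and then $c$ small enough for (P1)--(P3) to hold. The chain items and the leftover items contribute at most $4cm+n$ to the welfare. The main items contribute at most
\[\sum_{i=1}^n|A_i\cap P_{j^*,i}|+\sum_{i=1}^n\max_{y\ne p^*_T}|A_i\cap P_{\phi_i(y),i}| .\]
By (P3) and Lemma~\ref{lem:hidden}, the first sum has expectation at most $2m/n+1$. On a clean input, the second sum uses distinct indices and disjoint sets $A_i$, so it is bounded by (P2). The expected welfare is therefore at most
\[\bigl(1-(1-1/n)^n+\epsilon'+2/n+4c\bigr)m+n+2 .\]
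For suitable $n$, $\epsilon'$ and $c$ this is less than $(1-1/e+\epsilon)m$, whereas $\OPT=m$.
\end{proof}

\section{An Algorithm for Auctions with a Strict Equilibrium}

We use the following case of Jiang's result \cite{J22}. Let a convex function on $\R^d$ have a unique minimizer $x^*$, which lies in $\{0,1\}^d$. Suppose that an oracle, queried at $x$, answers YES if $x=x^*$, and otherwise returns a vector $g$ with $g\cdot x^*>g\cdot x$. Then a randomized algorithm finds $x^*$ with high probability using $O(d\log d)$ queries.

\begin{theorem}
Suppose that $n$ bidders have integer values of $poly(m)$ bits and that a strict equilibrium exists. Then a randomized protocol with $O(nm\log(nm))$ rounds and messages of $poly(m,n)$ bits finds the optimal allocation with high probability.
\end{theorem}

\begin{proof}
Let $(S_i)$ and $\pi$ be a strict equilibrium, and let $\hat v_i$ be the concave envelope of $v_i$ on $[0,1]^m$. The function $\hat v_i(x_i)-\pi\cdot x_i$ is maximized only at the indicator vector of $S_i$. Summing over $i$ shows that the equilibrium allocation $x^*$ is the unique maximizer of $\sum_i\hat v_i(x_i)$ subject to $x\ge0$ and $\sum_ix_i=(1,\dots,1)$.

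All bidders simulate Jiang's algorithm in dimension $d=nm$, using the public random bits. An infeasible query is separated without communication. For a feasible query $x$, each bidder announces a supergradient $g_i$ of $\hat v_i$ at $x_i$. It can be taken from a vertex of the polyhedron $\{(g,b):g(S)+b\ge v_i(S)\text{ for all }S\}$, so it has $poly(m)$ bits. If $x\ne x^*$, concavity shows that $(g_1,\dots,g_n)$ is a valid oracle answer.

Stop the simulation after $O(d\log d)$ queries, or earlier if it cannot continue. Either $x^*$ was among the queries, or all answers were valid and with high probability the output is $x^*$. In a last round, the bidders report their values for every integral allocation that was queried or output, and the best one is chosen.
\end{proof}

\end{document}
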